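\documentclass{amsart}
\usepackage{mathrsfs}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ho}{Ho}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\colim}{colim}
\newcommand{\SW}{\mathcal{SW}}
\newcommand{\T}{\mathcal T}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\Q}{\mathcal Q}
\newcommand{\N}{\mathcal N}
\newcommand{\G}{\mathcal G}
\newcommand{\A}{\mathcal A}
\newcommand{\bM}{\mathbf M}
\newcommand{\mZ}{\mathbb Z}
\newcommand{\mQ}{\mathbb Q}
\newcommand{\mF}{\mathbb F}
\newcommand{\mS}{\mathbb S}
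\newcommand{\hS}{\widehat{\mathbb S}}
\newcommand{\hL}{\widehat{\Lambda}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\sm}{\wedge}
\newcommand{\iso}{\cong}

\begin{document}

\title[The Steenrod algebra determines finite spectra]
{The Steenrod algebra determines the homotopy category of finite spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the homotopy category of finite spectra among all
triangulated categories by explicit algebraic axioms. The axioms do not
mention spaces or the stable homotopy groups of spheres, and no model is
assumed. At the prime $2$, finite spectra form the only connective
triangulated category over $\mZ_{(2)}$ whose cohomology operations form the
Steenrod algebra. In the presence of a smash product it is enough that the
dual of the algebra of operations is a polynomial ring on generators of
degrees $1,3,7,\dots$. The integral statement has one more axiom at each odd
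prime, which concerns the Moore object. As an application, these axioms can
replace the hypothesis about the stable stems in the known uniqueness
theorems for models and monoidal models of spectra.
\end{abstract}

\maketitle

\section{Introduction}

The known characterizations of the stable homotopy category take a large
part of that category as given. One of Margolis' axioms is that the small
objects form the Spanier-Whitehead category~\cite{margolis}. The uniqueness
theorem of Schwede and Shipley~\cite{SS} and its monoidal refinement by
Shipley~\cite{shipley} start from a model category in which the
endomorphisms of a generator are the stable stems $\pi_*^s$. Schwede's
rigidity theorem~\cite{rigid} starts from a model category and a
triangulated equivalence with the homotopy category of spectra, and the
extensions in~\cite{CNS} also require models. So all of these hypotheses
refer to groups that have not been computed. Moreover, the existence of a
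model is a real restriction on a triangulated category~\cite{MSS}.

Here we give axioms for finite spectra which can be written out in full and
which apply to an arbitrary triangulated category. Let $\T$ be generated by
an object $S$, and write $\pi_nX=\T(\Sigma^nS,X)$. For a subring $\Lambda$ of
$\mQ$ we call $\T$ {\em connective over $\Lambda$} if $\pi_nS=0$ for $n<0$,
$\pi_0S=\Lambda$, and each $\pi_nS$ is finitely generated over $\Lambda$.
Such a category has a unique ordinary mod $p$ cohomology theory. Its stable
operations form a graded algebra $\A_p(\T)$; see
Definition~\ref{def-steenrod}.

\begin{theorem}\label{intro-two}
Let $\T$ be connective over $\mZ_{(2)}$. Then $\T$ is triangulated
equivalent to the homotopy category of finite $2$-local spectra, with $S$
going to the sphere, if and only if $\A_2(\T)$ is isomorphic to the mod $2$
Steenrod algebra as a graded algebra.
\end{theorem}

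Thus the Adem relations and Verdier's axioms determine the $2$-primary
stable stems, with all of their products and Toda brackets.

At odd primes the Steenrod algebra also occurs in an algebraic category; see
Remark~\ref{rem-odd}. To exclude it we use Schwede's {\em $p$-order}, an
invariant of an object which is defined from the triangulation alone; see
Definition~\ref{def-order}.

\begin{theorem}\label{intro-integral}
Let $\T$ be connective over $\mZ$. Then $\T$ is triangulated equivalent to
the homotopy category of finite spectra, with $S$ going to the sphere, if and
only if
\begin{enumerate}
\item $\A_p(\T)$ is isomorphic to the mod $p$ Steenrod algebra for each prime
$p$, and
\item $S/p$ has $p$-order at most $p-2$ for each odd prime $p$.
\end{enumerate}
\end{theorem}

If $\T$ has a smash product then the dual of $\A_p(\T)$ is a commutative
ring, the ring of cooperations $H_*H$. In this case the Adem relations are a
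consequence of the shape of this ring.

\begin{theorem}\label{intro-monoidal}
Suppose that $\T$ has a smash product with unit $S$. In
Theorems~\ref{intro-two} and~\ref{intro-integral}, the condition on
$\A_p(\T)$ may be replaced by the condition that $H_*H$ is a free graded
commutative ring on the generators of Milnor's degrees. For $p=2$ this means
a polynomial ring with one generator in each degree $2^t-1$, $t\geq1$.
\end{theorem}

All three statements are contained in Theorem~\ref{thm-main}. The main
difficulty is that nothing in the hypotheses connects $\T$ with spectra. The
connection comes from the self-injectivity of the Steenrod algebra, which
forces $\T$ to have a model after completion.

\begin{theorem}\label{intro-model}
Let $\T$ be connective and suppose that the algebras $\A_p(\T)$ are as in one
of the theorems above. Then there is a ring spectrum $R$ and an exact functor
from $\T$ to the derived category of $R$ which takes $S$ to $R$ and induces
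profinite completion on all groups of morphisms.
\end{theorem}

This is Theorem~\ref{thm-model}. Its proof, in Sections~\ref{sec-deep}
and~\ref{sec-models}, builds a category of homotopy coherent arrows out of
Postnikov sections and then iterates the construction. In
Section~\ref{sec-rings} we show that $R$ is the completed sphere spectrum.

For categories with infinite coproducts we obtain the following.

\begin{corollary}\label{intro-margolis}
Let $\mathscr S$ be a triangulated category with coproducts and a small weak
generator $S$. Suppose that the triangulated subcategory generated by $S$
satisfies the conditions of Theorem~\ref{intro-integral}, or their variant in
Theorem~\ref{intro-monoidal}.
\begin{enumerate}
\item The small objects of $\mathscr S$ form a category triangulated
equivalent to the Spanier-Whitehead category of finite complexes.
\item Any stable model category with homotopy category $\mathscr S$ is
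Quillen equivalent to spectra.
\item If $\mathscr S$ is the homotopy category of a stable monoidal model
category in the sense of~\cite{shipley}, with unit $S$, then $\mathscr S$ is
monoidally equivalent to the homotopy category of spectra.
\end{enumerate}
\end{corollary}

In the absence of a model our results concern only the small objects, and we
do not claim that the equivalence is monoidal. In particular we do not prove
Margolis' conjecture, which is about the passage from small objects to all
objects.

{\em Earlier work:} The strategy of comparing a ring spectrum with the sphere
through Steenrod operations and the first $p$-torsion class is due to Schwede
and Shipley~\cite{SS,two,rigid}. They assume that the homotopy groups are
already the right ones; the counting argument of Lemma~\ref{lem-count}
replaces that assumption. The $p$-order and Lemma~\ref{lem-alpha} are
Schwede's~\cite{order}. Proposition~\ref{prop-deep} adapts the theorem of Lin
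and Margolis that there are no essential maps from $H\mF_p$ to a finite
spectrum~\cite{lin,margolis}. The completion in Section~\ref{sec-deep} is in
the spirit of Neeman's Cauchy completions~\cite{neeman}. Our arrow extensions
are triangles of recollements in the sense of~\cite{IKM}, and the idea of
recording higher structure in a tower of categories of cubes is
Keller's~\cite{keller}.

\section{Triangulated category preliminaries}\label{sec-prelim}

Subcategories are full and closed under isomorphism. A class of objects {\em
generates} the smallest triangulated subcategory containing it. A cone of
$m\cdot\id_X$ is denoted $X/m$. We use stable $\infty$-categories as models,
and ring spectra are associative in the structured sense. The derived
category of right $R$-modules is $\D(R)$.

Fix a proper subring $\Lambda$ of $\mQ$. From now on a {\em prime} is a prime
which is not invertible in $\Lambda$. Let $\hL=\prod_p\mZ_p$, let $\hS$ be
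the corresponding completion of the sphere spectrum $\mS$, and let
$\SW_\Lambda$ be the homotopy category of finite $\Lambda$-local spectra.

Let $\T$ be connective over $\Lambda$. By induction on cells, every
$\T(X,Y)$ is a finitely generated $\Lambda$-module. Hence $\T$ is countable
up to equivalence. An object is {\em torsion} if its identity has finite
order. These objects form a triangulated subcategory $\T_\tors$ which
contains every $S/m$. The group $\T(X,Y)$ is finite if $X$ or $Y$ is torsion.

\begin{definition}\label{def-postnikov}
Let $X$ be torsion and $k\geq0$. A {\em $k$th Postnikov sequence} of $X$ is a
sequence
\[ X=X_{k,0}\to X_{k,1}\to X_{k,2}\to\cdots \]
in which $X_{k,i}$ is the cone of a map to $X_{k,i-1}$ from a finite sum of
objects $\Sigma^{k+i}S/m$, chosen to be surjective on $\pi_{k+i}$.
\end{definition}

Such sequences exist and consist of torsion objects. We have
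$\pi_jX_{k,i}=\pi_jX$ for $j\leq k$ and $\pi_jX_{k,i}=0$ for $k<j\leq k+i$.

\begin{definition}\label{def-steenrod}
Let $H^{(i)}=(S/p)_{0,i}$ and set $H^n(Y)=\colim_i\T(Y,\Sigma^nH^{(i)})$. The
{\em Steenrod algebra} $\A_p(\T)$ consists in degree $n$ of the natural
transformations $H^0\to H^n$. This is the group $\lim_iH^n(H^{(i)})$. The
product is composition.
\end{definition}

Suppose that $h$ is a cohomological functor with $h(S)=\mF_p$ and
$h(\Sigma^nS)=0$ for $n\neq0$. Then $1\in h(S)$ extends uniquely over each
$H^{(i)}$, and this gives an isomorphism $H^0\iso h$. So $\A_p(\T)$ does not
depend on the choices. It is connected and finite dimensional in each degree.

\begin{definition}\label{def-milnor}
{\em Milnor's ring} is $\mF_2[\xi_1,\xi_2,\dots]$ with $|\xi_t|=2^t-1$ if
$p=2$. For odd $p$ it is $E(\tau_0,\tau_1,\dots)\otimes
\mF_p[\xi_1,\xi_2,\dots]$ with $|\tau_t|=2p^t-1$ and $|\xi_t|=2p^t-2$. A
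graded algebra is of {\em Milnor type} if it admits a Hopf algebra structure
whose dual is isomorphic to Milnor's ring as a graded ring.
\end{definition}

No condition is placed on the coproduct of the dual. The classical Steenrod
algebra $\A_p$ is of Milnor type~\cite{milnor}.

\begin{definition}[\cite{order}]\label{def-order}
Every object of a triangulated category has {\em $p$-order} at least $0$. An
object $X$ has $p$-order at least $k\geq1$ if every map $K\to X$ has an
extension $K/p\to X$ whose cone has $p$-order at least $k-1$.
\end{definition}

So $X$ has $p$-order $0$ exactly when $p\cdot\id_X\neq0$. Schwede shows that
the mod $p$ Moore spectrum has $p$-order $p-2$ among finite $p$-local
spectra~\cite{order}. The same holds in $\SW_\Lambda$, because every finite
$p$-local spectrum is the localization of a finite one.

\begin{definition}\label{def-ring-model}
A {\em ring model} of $\T$ is a ring spectrum $R$ and an exact functor
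$\Phi\colon\T\to\D(R)$ with $\Phi S=R$, such that each map
$\pi_nX\to\pi_n\Phi X$ is isomorphic to the completion
$\pi_nX\to\pi_nX\otimes\hL$.
\end{definition}

Here $R$ is complete, so it is an $\hS$-algebra. Induction on the cells of
$X$ gives
\begin{equation}\label{eq-complete}
\T(X,Y)\otimes\hL\iso[\Phi X,\Phi Y]_R.
\end{equation}
In particular $\Phi$ is bijective on maps to or from a torsion object. We use
two consequences of this. First, the colimit of the $\Phi H^{(i)}$ is the
$R$-module $H\mF_p$, and $\A_p(\T)\iso[H\mF_p,H\mF_p]^*_R$. Second, if $X$ is
torsion and $\Phi X$ has $p$-order at least $k$, then so does $X$. This
follows by induction on $k$, since the required extensions lift along $\Phi$
and their cones are torsion.

\section{The characterization and Margolis' axioms}\label{sec-main}

In this section we deduce the results of the introduction from
Theorems~\ref{thm-ring} and~\ref{thm-model}. A {\em smash product} on $\T$ is
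a symmetric monoidal product with unit $S$ which is exact in each variable
and commutes with suspension, with the usual signs~\cite[Appendix A]{hps}.

\begin{theorem}\label{thm-main}
For $\T$ connective over $\Lambda$, the following are equivalent.
\begin{enumerate}
\item There is a triangulated equivalence $\T\to\SW_\Lambda$ taking $S$ to
the sphere.
\item $\A_p(\T)\iso\A_p$ for each prime $p$, and $S/p$ has $p$-order at most
$p-2$ for each odd prime $p$.
\item $\T$ admits a smash product for which $H_*H$ is isomorphic to Milnor's
ring for each prime $p$, and $S/p$ has $p$-order at most $p-2$ for each odd
prime $p$.
\item For each prime $p$, including $2$, the algebra $\A_p(\T)$ is of Milnor
type and $S/p$ has $p$-order at most $p-2$.
\end{enumerate}
\end{theorem}

We first explain the ring in condition (3).

\begin{proposition}\label{prop-monoidal}
If $\T$ has a smash product, then $\A_p(\T)$ is a Hopf algebra dual to the
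graded commutative ring $H_*H=\colim_i\pi_*(H^{(i)}\sm H^{(i)})$. If $p=2$
and this is Milnor's ring, then $2\cdot\id_{S/2}\neq0$.
\end{proposition}

\begin{proof}
A smash product of objects $H^{(i)}$ is built from $S$ by attaching
$1$-cells along $p$ and cells of higher dimension. So its group $H^0$
restricts isomorphically to $H^0(S)$. Hence the ind-object $H=(H^{(i)})$ has
a unique unital product, and this product is associative and commutative. The
K\"unneth maps and the Kronecker pairing are isomorphisms by induction on
cells. The product of $H$ now induces a coproduct on $H^*(H)=\A_p(\T)$, which
expresses the action of an operation on external products. It is therefore
multiplicative, and it is dual to the product of $H_*H$.

Let $p=2$, let $\beta$ be the nonzero operation of degree $1$, and let $x$
generate $H^0(S/2)$. Then $\beta x\neq0$, since $H$ has no further cells
below dimension $2$. As $\xi_1^2\neq0$, there is an operation $\theta$ of
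degree $2$ with $\theta(x\sm x)=\beta x\sm\beta x\neq0$. So the cone
$S/2\sm S/2$ of $2\cdot\id_{S/2}$ is not isomorphic to
$S/2\oplus\Sigma S/2$.
\end{proof}

\begin{proposition}\label{prop-descent}
If $\T$ has a ring model with $R=\hS$, then condition (1) of
Theorem~\ref{thm-main} holds.
\end{proposition}

\begin{proof}
Define the spectrum $FX$ as the homotopy pullback of
\[ \Phi X\longrightarrow(\Phi X)_\mQ\longleftarrow H(\pi_*X\otimes\mQ). \]
Then $\pi_*FX=\pi_*X$, and $FX\to\Phi X$ is a mod $p$ equivalence for each
$p$. Since $\Phi X$ is a finite cell $\hS$-module, the mod $p$ homology of
$FX$ vanishes above a degree independent of $p$. So $FX$ lies in
$\SW_\Lambda$, and $\hS\sm FX\simeq\Phi X$. Also $FS$ is the sphere.

Both $\T(X,Y)$ and $[FX,FY]$ are finitely generated $\Lambda$-modules with
completion $[\Phi X,\Phi Y]_{\hS}$. Since $\pi_nS$ is finite for $n>0$, both
have rationalization $\Hom(\pi_*X\otimes\mQ,\pi_*Y\otimes\mQ)$. By the
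arithmetic square, each is the subgroup of those maps $\Phi X\to\Phi Y$ which
carry $\pi_*X\otimes\mQ$ into $\pi_*Y\otimes\mQ$. This makes $F$ a fully
faithful functor that commutes with suspension.

Given a distinguished triangle $X\to Y\to Z\to\Sigma X$, let $C$ be a cone of
$FX\to FY$. We need a map $FZ\to C$ under $FY$ and over $\Sigma FX$. These
two conditions are linear equations in finitely generated $\Lambda$-modules.
They have a solution over $\hL$ because $\Phi$ is exact, and so they have one
over $\Lambda$ by faithful flatness. The five lemma on homotopy groups shows
that a solution is an isomorphism. So $F$ is exact. Its image contains the
sphere, and hence $F$ is an equivalence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Condition (1) implies (2) and (3) by the results of Milnor and Schwede quoted
in Section~\ref{sec-prelim}. Proposition~\ref{prop-monoidal} shows that (3)
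implies (4). Under (2) or (4), Theorem~\ref{thm-model} provides a ring model
$R$, and Theorem~\ref{thm-ring} shows that $R\simeq\hS$. Then (1) follows
from Proposition~\ref{prop-descent}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{intro-margolis}]
The subcategory $\T$ generated by $S$ is equivalent to $\SW_\mZ$, in which
idempotents split. The small objects of $\mathscr S$ are the retracts of
objects of $\T$~\cite[Theorem 2.1.3]{hps}. This proves (1).

Given a model category, the profinite completions of the mapping spectra out
of $S$ define a ring model of $\T$. Theorem~\ref{thm-ring} shows that the
action map $\pi_*^s\to\pi_*S$ is bijective after completion, and so it is
bijective. Thus $S$ is a small weak generator whose graded endomorphisms are
free over $\pi_*^s$ on the identity. By the uniqueness theorem of~\cite{SS}
this implies (2), and by~\cite[Theorem 1.4]{shipley} it implies (3).
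\end{proof}

\begin{remark}\label{rem-odd}
We indicate the reason for the extra axiom at odd primes; this is not used in
any proof. Take the subcategory generated by $BP_*$ in the derived category
of differential graded $BP_*BP$-comodules. Its groups $\pi_*S$ form the
Adams-Novikov $E_2$-term. Its cooperations are
$\Tor^{BP_*}(\mF_p,\mF_p\otimes_{BP_*}BP_*BP)$, which is the associated
graded of the dual Steenrod algebra with respect to the number of $\tau$'s.
For odd $p$ Milnor's formulas are homogeneous in this number, so the Steenrod
algebra is unchanged. This category is algebraic, and so $S/p$ has infinite
$p$-order~\cite{order}.
\end{remark}

\section{Ring spectra}\label{sec-rings}

Here we assume that a ring model is given and identify it.

\begin{theorem}\label{thm-ring}
Let $R$ be a ring model of a category $\T$ which satisfies condition (2) or
(4) of Theorem~\ref{thm-main}. Then the unit $\hS\to R$ is an equivalence.
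\end{theorem}

The first lemma accounts for the missing axiom at the prime $2$.

\begin{lemma}\label{lem-two}
If $R$ is a ring model of $\T$ and $\A_2(\T)\iso\A_2$, then
$2\cdot\id_{R/2}\neq0$.
\end{lemma}

\begin{proof}
We work with $R$-modules, and use the isomorphism to name the operations.
Then $Sq^1$ is the Bockstein, as it is the only nonzero operation of degree
$1$. Let $C$ be the cone of the bottom class $x\colon R/2\to H\mF_2$. Its
homotopy starts in degree $2$, and $H^*C$ is the part of $\A_2$ in degrees at
least $2$. Consider the class in $H_3(C;\mF_2)$ which is $0$ on $Sq^1Sq^2$
and $1$ on $Sq^2Sq^1$. Its Bockstein vanishes, so it lifts to
$H_3(C;\pi_0R)$. It then lifts to $\pi_3C$ by the Hurewicz theorem. Let
$b\in\pi_2(R/2)$ be the boundary of a lift. Then $Sq^2Sq^1x\neq0$ in the cone
of $b$.

If $2b=0$, then $b$ extends to a map $\Sigma^2R/2\to R/2$. The cone of this
map has cohomology in degrees $0,1,3,4$, with $Sq^1Sq^2Sq^1x\neq0$ and
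$Sq^2x=0$. This contradicts the relation $Sq^1Sq^2Sq^1=Sq^2Sq^2$.
\end{proof}

Let $\alpha_1$ generate the $p$-torsion of $\pi^s_{2p-3}$; for $p=2$ this is
$\eta$. The next lemma comes from Schwede's theory of coherent actions of
Moore spectra~\cite{rigid,order}. We include a proof in the form needed here.

\begin{lemma}\label{lem-alpha}
Let $R$ be a ring model. If the image of $\alpha_1$ in $\pi_{2p-3}R$ is
divisible by $p$, then $R/p$ has $p$-order at least $p-1$ in $\D(R)$.
\end{lemma}

\begin{proof}
Let $M=\mS/p$. The hypothesis says that $\alpha_1$ vanishes on the bottom
cell of $M\sm R$. For $p=2$ the claim follows because $2\cdot\id_M$ factors
through $\eta$ on the bottom cell.

Let $p$ be odd. We may replace $R$ by its $p$-complete factor and work
$p$-locally. Let $P'$ be the free commutative filtered ring spectrum on the
pointed filtered spectrum $\mS\to M=M=\cdots$, which starts in filtration
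$0$. Its associated graded is free on $S^1$ in weight $1$. This is trivial in
weight $i$ for $1<i<p$, where $\Sigma_i$ acts by the sign. Attach associative
cells of filtration less than $p$ to the unit, to obtain a map $P\to P'$ of
filtered rings which is an equivalence in filtrations less than $p$. Then
$P_0=\mS$ and $P_1\simeq\dots\simeq P_{p-1}\simeq M$.

Let $A$ be the associated graded of $H\mF_p\sm P$. Its quotient by the
weights above $1$ is an exterior algebra $E(x)$, and $A\to E(x)$ is an
equivalence in weights less than $p$. In weight $p$ the bar construction of
$A$ is acyclic, since there are no cells of that weight. That of $E(x)$ is
$\mF_p$ in degree $2p$. Comparing the two shows that $A$ is $\mF_p$ in degree
$2p-2$ in weight $p$. Hence $P_p=M\cup e^{2p-2}$. The attaching map lies in
$\pi_{2p-3}M$, which is generated by $\alpha_1$.

Call a filtered $P$-module $X$ in $R$-modules {\em $k$-coherent} if the maps
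$X_1\to\dots\to X_k$ are equivalences. We claim that $X_1$ then has $p$-order
at least $k-1$, for $1\leq k\leq p$. Let $k\geq2$. A map $K\to X_1$ extends
to the free $P$-module on $K$ placed in filtration $1$. In filtration $2$
this is an extension $K/p\to X_2\simeq X_1$. The cone of the module map is
$(k-1)$-coherent once its filtration is lowered by one. So the claim follows
by induction.

By hypothesis $P_p\sm R\simeq R/p\oplus\Sigma^{2p-2}R$. In $P\sm R$, cone off
the free module on the second summand, placed in filtration $p$. The result
is $p$-coherent with $X_1=R/p$.
\end{proof}

For $p=2$ we write $\beta=Sq^1$ and $P^n=Sq^{2n}$.

\begin{lemma}\label{lem-count}
Let $B$ be of Milnor type and let $u\colon B\to\A_p$ be a map of graded
algebras whose image contains $\beta$ and $P^1$. Then $u$ is an isomorphism.
\end{lemma}

The map $u$ is not assumed to preserve coproducts.

\begin{proof}
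The two algebras have the same dimension in each degree, so it suffices to
show that $u$ is onto. Otherwise, the first degree $d$ in which this fails is
that of an algebra generator $P^n$, with $n=p^j$ and $j\geq1$. Below degree
$d$ the map $u$ is bijective. In degree $d$ its image consists of the
decomposables, and each of these is the image of a decomposable element.
Milnor's relation
\[ P^n\beta-\beta P^n=(P^1\beta-\beta P^1)P^{n-1} \]
shows that the cokernel of $u$ in degree $d+1$ is spanned by $\beta P^n$. So
the kernel in degree $d+1$ has dimension at most one.

The dual of $u$ is a map of coalgebras which is bijective through degree
$2p-1$. So the dual $B_*$ contains nonzero primitives $\tau$ of degree $1$
and $\xi$ of degree $2p-2$, and an element $\tau'$ with coproduct
\[ \tau'\otimes1+\xi\otimes\tau+1\otimes\tau'. \]
Since $B_*$ is Milnor's ring, $\xi^n$ is not zero. It is primitive, so it
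vanishes on decomposables. Choose $z\in B^d$ with $\langle z,\xi^n\rangle=1$.
After subtracting a decomposable element we may assume that $u(z)=0$.

The coproduct of $\tau'\xi^{n-1}$ has component $\xi^n\otimes\tau$ in
bidegree $(d,1)$ and zero in bidegree $(1,d)$. For $\tau\xi^n$ these
components are $\xi^n\otimes\tau$ and $\tau\otimes\xi^n$. Pairing with these
two elements shows that $z\beta'$ and $\beta'z$ are linearly independent,
where $\beta'$ spans $B^1$. Both lie in the kernel of $u$, which is a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-ring}]
Fix $p$, and write $H=H\mF_p$ and $B=\A_p(\T)$. Restriction of scalars gives
an algebra map $u\colon B\to\A_p$, which is dual to
$\pi_*(H\sm H)\to\pi_*(H\sm_RH)$. Its image contains $\beta$ because
$\mZ/p^2$ is a $\pi_0R$-module.

Suppose that $m\geq1$ and that $\pi_jR\otimes\mZ_p=0$ for $0<j<m$. Then the
first homotopy group of $H\sm_RH\pi_0R$ above degree $0$ is $\pi_mR/p$, in
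degree $m+1$. Reducing mod $p$ gives a natural isomorphism
$\pi_{m+1}(H\sm_RH)\iso\pi_mR/p$. Now $B^j=0$ for $1<j<2p-2$, so by induction
we may take $m=2p-3$. In degree $2p-2$ the dual of $u$ is therefore the map
$\pi^s_{2p-3}/p\to\pi_{2p-3}R/p$.

The $p$-order of $R/p$ is at most that of $S/p$. So it is at most $p-2$,
either by hypothesis or by Lemma~\ref{lem-two}. By Lemma~\ref{lem-alpha} the
map above is nonzero, and so $P^1$ is in the image of $u$. By
Lemma~\ref{lem-count}, $u$ is an isomorphism.

It follows that the action map $R\sm H\to H$ becomes an equivalence under
$H\sm_R-$. Its cone is bounded below and has homotopy groups killed by $p^2$.
A lowest nonzero homotopy group would survive under $H\sm_R-$, so the cone is
trivial. Thus $\hS\to R$ is an isomorphism on mod $p$ homology for each $p$.
Both spectra are connective and complete, so this map is an equivalence.
\end{proof}

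\section{Deep triangulated categories}\label{sec-deep}

We now turn to the construction of ring models.

\begin{theorem}\label{thm-model}
If $\T$ is connective over $\Lambda$ and each $\A_p(\T)$ is of Milnor type,
then $\T$ has a ring model.
\end{theorem}

The following definition isolates the properties of Postnikov sequences that
we use. Condition (D2) is the essential one.

\begin{definition}\label{def-deep}
A small triangulated category $\C$ with finite sets of morphisms is {\em
deep} if it has a generating set $\G$, with sequences
$X=X_{k,0}\to X_{k,1}\to\cdots$ for $X\in\G$ and $k\geq0$, which satisfy the
following conditions for every $X\in\G$.
\begin{itemize}
\item[(D1)] For $Y\in\C$ and each $k$, the sequence $\C(Y,X_{k,i})$ is
eventually constant. If $k$ is large, depending on $X$ and $Y$, all of its
maps are bijective.
\item[(D2)] For $Y\in\C$ and each $k$, $\lim_i\C(X_{k,i},Y)=0$.
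\item[(D3)] For $Y\in\G$, $l\geq0$ and $n\in\mZ$, the functor
$\colim_j\C(-,\Sigma^nY_{l,j})$ inverts all of the maps $X\to X_{k,i}$ once
$k$ is large.
\end{itemize}
\end{definition}

\begin{theorem}\label{thm-deep}
A countable deep triangulated category is triangulated equivalent to the
homotopy category of a stable $\infty$-category.
\end{theorem}

This is proved in Section~\ref{sec-models}. In this section we show that
$\T_\tors$ is deep and deduce Theorem~\ref{thm-model}.

We need a triangulated category in which our sequences have colimits. Fix a
nonprincipal ultrafilter $U$ on the natural numbers. For a small triangulated
category $\C$, the ultrapower $\C^U$ has as objects the families $(X_i)$ and
as morphisms the ultraproducts $\prod_U\C(X_i,Y_i)$. It is triangulated by
the triangles which are distinguished for almost all $i$. We regard objects
of $\C$ as constant families, and set
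\[ \widehat\C=\C^U/\{N:\C^U(Y,N)=0\text{ for all }Y\in\C\}. \]
For $Y\in\C$ we have $\widehat\C(Y,W)=\C^U(Y,W)$. An ultrapower of a finite
set is that set. So $\widehat\C(Y,Z)=\C(Y,Z)$ whenever the latter is finite.

We use the following diagonal argument several times. Given sets
$A_1,A_2,\dots$ in $U$, let $f(i)$ be the largest $m\leq i$ with
$i\in A_1\cap\dots\cap A_m$. Then $f$ tends to infinity along $U$. We call
$f$ the {\em diagonal function} of the $A_j$.

\begin{lemma}\label{lem-cauchy}
Let $Q_0\to Q_1\to\cdots$ be a sequence in $\C$ such that $\C(Y,Q_i)$ is
eventually constant for each $Y$. Let $Q=(Q_i)$. Then
$\widehat\C(Q,W)\to\lim_j\widehat\C(Q_j,W)$ is bijective for all
$W\in\widehat\C$.
\end{lemma}

\begin{proof}
For any diagonal function $f$, the map $(Q_{f(i)})\to Q$ is bijective on maps
from objects of $\C$. So it is invertible in $\widehat\C$.

Let compatible maps $Q_j\to W$ be represented by families
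$g_{j,i}\colon Q_j\to W_i$. Let $A_j$ be the set of $i$ for which $g_{j,i}$
restricts to $g_{j-1,i}$. With $f$ the diagonal function, the family
$g_{f(i),i}$ is a map $(Q_{f(i)})\to W$ with the given restrictions.

Now suppose that all restrictions of $g\colon Q\to W$ vanish. After replacing
$W$ by an isomorphic object, $g$ is a map in $\C^U$. Let $A_j$ be the set of
$i\geq j$ for which $g_i$ vanishes on $Q_j$. Then $g$ vanishes on
$(Q_{f(i)})$, and so $g=0$.
\end{proof}

The next lemma is classical for the Steenrod
algebra~\cite[Chapters 13 and 15]{margolis}.

\begin{lemma}\label{lem-injective}
An algebra $B$ of Milnor type is injective as a graded left $B$-module and
has no nonzero finite submodule.
\end{lemma}

\begin{proof}
We use the structure theory of~\cite{MM}. First we show that $B$ is a union
of finite sub-Hopf algebras. Let $B_{(j)}$ be the dual of the quotient of
$B_*$ by the $p^j$th powers of elements of positive degree. These sub-Hopf
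algebras exhaust $B$, and $B_{(0)}=\mF_p$. The quotient
$B_{(j+1)}/\!/B_{(j)}$ is primitively generated, since $p$th powers vanish in
its dual. Its primitives have a basis in the degrees $p^j|\xi_t|$, together
with the degrees $|\tau_t|$ if $j=0$ and $p$ is odd. For degree reasons, the
basis elements with $t\leq n$ span a restricted Lie subalgebra. So the
finitely generated subalgebras of this quotient are finite.

Let $A\subset B_{(j+1)}$ be a finitely generated sub-Hopf algebra. Its image
$A''$ in the quotient is finite. The Hopf kernel $A'\subset B_{(j)}$ of
$A\to A''$ is finitely generated, because
$\Tor_1^{A'}(\mF_p,\mF_p)\iso\Tor_1^A(\mF_p,A'')$ is finite. By induction on
$j$, $A'$ is finite, and hence so is $A$.

Each such $A$ is a Frobenius algebra, and $B$ is free over $A$. So $B_*$ is
flat over every $A$, and hence over their union $B$. Therefore its dual $B$
is injective. An element of $B$ killed by the augmentation ideal of $A$ has
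at least the top degree of $A$. These top degrees are unbounded, so $B$ has
no nonzero finite submodule.
\end{proof}

\begin{proposition}\label{prop-deep}
If each $\A_p(\T)$ is of Milnor type, then $\T_\tors$ is deep.
\end{proposition}

\begin{proof}
Take all objects as generators, with their Postnikov sequences. The cone of
$X_{k,i-1}\to X_{k,i}$ is a sum of objects $\Sigma^{k+i+1}S/m$. Given $Y$,
the groups $\T(Y,\Sigma^jS/m)$ vanish for large $j$, uniformly in $m$. This
gives (D1). The functor in (D3) vanishes on $\Sigma^jS$ for large $j$, which
gives (D3).

For (D2) we work in $\widehat\T$, where $\pi_*$ detects zero objects. Let
$Q_kX=(X_{k,i})_i$ and $H_p=Q_0(S/p)$. By Lemma~\ref{lem-cauchy} we must show
that $\widehat\T(Q_kX,Y)=0$ for torsion objects $X$ and $Y$.

Suppose that $\bigoplus_n\pi_nW$ is finite, as it is for $W=Q_kX$. An element
of prime order $p$ in the top group $\pi_nW$ extends over all of the
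$\Sigma^nH^{(i)}$, and hence to a map $\Sigma^nH_p\to W$. The cone has
smaller homotopy. So $W$ lies in the subcategory $\mathcal H$ generated by
the $H_p$. It therefore suffices to show that every map
$g\colon\Sigma^nH_p\to Y$ is zero.

By Lemma~\ref{lem-cauchy}, $H_p$ has graded endomorphism algebra
$B=\A_p(\T)$. Write $H^*W=\widehat\T(W,\Sigma^*H_p)$ and consider
\[ \widehat\T(\Sigma^nH_p,W)\longrightarrow\Hom_B(H^*W,H^*\Sigma^nH_p). \]
Both sides are homological in $W$, by Lemma~\ref{lem-injective}. The map is
bijective for shifts of $H_p$, and both sides vanish for shifts of $H_\ell$
with $\ell\neq p$. So it is bijective for $W\in\mathcal H$.

Since $H^*Y$ is finite, Lemma~\ref{lem-injective} shows that $g$ is zero in
cohomology. So its composite with $Y\to Q_kY$ vanishes for every $k$. By
(D1), the restriction of $g$ to each $\Sigma^nH^{(i)}$ vanishes. Hence $g=0$
by Lemma~\ref{lem-cauchy}.
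\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-model}]
By Proposition~\ref{prop-deep} and Theorem~\ref{thm-deep}, we may identify
$\T_\tors$ with $\Ho(\bM)$ for a stable $\infty$-category $\bM$. For
$X\in\T$, the functor $\T(-,X)$ on $\T_\tors$ is cohomological, so its
category of elements is filtered. That category is also countable. So there
is a sequence of torsion objects $X_i$ over $X$ with
$\colim_i\T(A,X_i)=\T(A,X)$ for all torsion $A$. Lift the sequence to $\bM$,
and let $\Psi X$ be its colimit in $\Ind(\bM)$.

Suppose that $W\in\Ind(\bM)$ has $[A,W]$ finite for all $A\in\bM$. By the
Milnor sequence, maps $\Psi X\to W$ are the same as natural transformations
$\T(-,X)\to[-,W]$ on $\T_\tors$. This makes $\Psi$ a functor to
$\Ho(\Ind(\bM))$ which commutes with suspension.

To see that $\Psi$ is exact, let $\Delta$ be a distinguished triangle
$X\to Y\to Z\to\Sigma X$. Let $\Delta'$ be a distinguished triangle on
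$\Psi X\to\Psi Y$, with third term $Z'$. After reindexing, $X\to Y$ is
covered by a map of sequences $X_i\to Y_i$. Complete this to a sequence of
distinguished triangles $\Delta_i$. The maps of triangles $\Delta_i\to\Delta$
with the given first two components form an inverse system of nonempty finite
sets. So they can be chosen compatibly, and the same is true for $\Delta'$.
By the five lemma, for torsion $A$ the sequence $\colim_i\T(A,\Delta_i)$ maps
isomorphically to both $\T(A,\Delta)$ and $[A,\Delta']$. By the previous
paragraph we obtain an isomorphism $\Psi Z\to Z'$ which identifies
$\Psi\Delta$ with $\Delta'$.

Let $R$ be the endomorphism ring spectrum of $\Psi S$, and let $\Phi Y$ be
the mapping spectrum from $\Psi S$ to $\Psi Y$. For $X=S$ we may take
$X_i=\Sigma^{-1}S/i!$. Since the homotopy groups of $Y$ are finitely
generated,
\[ \pi_n\Phi Y=\lim\nolimits_i\T(\Sigma^{n-1}S/i!,Y)=\pi_nY\otimes\hL.
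\qedhere \]
\end{proof}

\section{Construction of models}\label{sec-models}

It remains to prove Theorem~\ref{thm-deep}. We first enlarge a deep category
to one that behaves like its category of coherent arrows. Iteration then
gives coherent diagrams indexed by simplicial complexes, and these are
assembled into a model.

For triangulated subcategories $\E$ and $\Q$ with $\Hom(\E,\Q)=0$, let
$\E*\Q$ be the class of objects $X$ which lie in a triangle
$eX\to X\to qX\to\Sigma eX$ with $eX\in\E$ and $qX\in\Q$. Recall that $\E*\Q$
is a triangulated subcategory, that the triangle is functorial, and that the
truncations $e$ and $q$ are exact.

\begin{definition}
An {\em arrow extension} of $\C$ is a triangulated category $\C'=\E*\Q$ which
contains $\C$ as a triangulated subcategory, such that
\[ \Hom(\E,\Q)=\Hom(\Q,\C)=\Hom(\C,\E)=0 \]
and the truncations restrict to equivalences $e\colon\C\to\E$ and
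$q\colon\C\to\Q$.
\end{definition}

The example to have in mind is the homotopy category of arrows in a model,
with $eX=(0\to X)$, $qX=(X\to0)$, and $\C$ embedded by the identity arrows.
In general, the three vanishing conditions give natural isomorphisms
\begin{equation}\label{eq-table}
\Hom(eX,eY)\iso\Hom(qX,qY)\iso\Hom(\Sigma^{-1}qX,eY)\iso\C(X,Y).
\end{equation}

\begin{proposition}\label{prop-arrow}
Every deep category has an arrow extension which is deep.
\end{proposition}

\begin{proof}
For $X\in\G$ let $Q_kX=(X_{k,i})_i$ in $\widehat\C$, and choose a triangle
$E_kX\to X\to Q_kX$. By Lemma~\ref{lem-cauchy}, the conditions (D1)--(D3)
have the following consequences for $Z\in\C$ and $Y\in\G$:
\begin{itemize}
\item[(a)] $\Hom(Z,E_kX)=0$ for large $k$;
\item[(b)] $\Hom(Q_kX,Z)=0$ for all $k$;
\item[(c)] $\Hom(E_kX,\Sigma^nQ_lY)=0$ for fixed $l$ and $n$ and large $k$.
\end{itemize}
Pass to the ultrapower $\D=\widehat\C^{\,U}$. It contains $\C$ as a full
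subcategory, and it contains the objects $EX=(E_kX)_k$ and $QX=(Q_kX)_k$. Let
$\N$ be the thick subcategory of those $N\in\D$ with
\[ \D(Z,N)=0,\qquad\D(N,Z)=0,\qquad\D(N,\Sigma^nQ_lY)=0 \]
for all $Z\in\C$, $Y\in\G$, $l$ and $n$. The objects $EX$ satisfy the first
and third of these conditions, and the objects $QX$ satisfy the second.
Passing to $\D/\N$ does not change maps to or from objects of $\C$. So $\C$
is full in $\D/\N$, and there $\Hom(\C,EX)=\Hom(QX,\C)=0$.

We claim that every map $EX\to\Sigma^nQY$ in $\D/\N$ is zero. Represent it by
a map $g\colon W\to\Sigma^nQY$ and a map $W\to EX$ with cone in $\N$. Then
$W$ satisfies the third condition above. Fix $l$. By (c), for large $k$ there
is a map $t_{k,l}\colon Q_kY\to Q_lY$ under $Y$. The set $A_l$ of those $k$
for which $t_{k,l}$ is defined and $\Sigma^nt_{k,l}\circ g_k=0$ lies in $U$.
Let $f$ be the diagonal function of these sets. We obtain a map
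\[ t=(t_{k,f(k)})\colon QY\longrightarrow(Q_{f(k)}Y)_k \]
under $Y$, with $\Sigma^nt\circ g=0$. By (b), the cone of $t$ satisfies the
second condition. By the octahedral axiom it is also a shifted cone of a map
$EY\to(E_{f(k)}Y)_k$, so it satisfies the first and third by (a) and (c).
Thus $t$ is invertible in $\D/\N$, and the claim follows.

Let $\E$ and $\Q$ be generated in $\D/\N$ by the $EX$ and the $QX$. Then
$\C'=\E*\Q$ contains $\G$, and so it contains $\C$. The functors $e$ and $q$
are fully faithful on $\C$ by~\eqref{eq-table}, and their images contain the
generators. So $\C'$ is an arrow extension.

By~\eqref{eq-table}, $\C'$ has finite sets of morphisms. It is generated by
the $eX$ and $qX$ for $X\in\G$, and we use the sequences $eX_{k,i}$ and
$qX_{k,i}$. When $Y$ lies in $\E$ or $\Q$, conditions (D1)--(D3) follow from
those for $\C$, by~\eqref{eq-table} and $\Hom(\E,\Q)=0$. Conditions (D1) and
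(D2) then follow for all $Y\in\E*\Q$, by the five lemma and the exactness of
inverse limits of finite groups.
\end{proof}

Now let $\C=\C_0$ be deep, and choose an arrow extension $\C_n$ of $\C_{n-1}$
for each $n\geq1$. We identify $\C_{n-1}$ with a subcategory of $\C_n$ {\em
by means of $e$}, and write $c_n$ for the original inclusion. So there are
natural triangles
\[ X\to c_nX\to q_nX\to\Sigma X\qquad(X\in\C_{n-1}). \]
They show that $\C_n=q_n\C_{n-1}*c_n\C_{n-1}$. Hence the fully faithful
functor $\Sigma^{-1}q_n$ has an exact right adjoint, which is the identity on
$\C_{n-1}$ and kills $c_n\C_{n-1}$. Composing these adjoints gives an exact
retraction
\[ r\colon\C_\infty=\textstyle\bigcup_n\C_n\longrightarrow\C,
\qquad rc_n=0,\qquad rq_n\iso\Sigma r. \]

Let $[n]=\{1,\dots,n\}$, with set of subsets $2^{[n]}$. A {\em complex} is a
finite family of finite sets which is closed under taking subsets. So the
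empty simplex belongs to every complex except the void one. Unless stated
otherwise, vertices are positive integers. For $\sigma=\{i_1<\dots<i_k\}$ let
$\C(\sigma)=q_{i_k}\cdots q_{i_1}\C$. These subcategories generate
$\C_\infty$. Induction on the largest vertex, using~\eqref{eq-table}, shows
that $\Hom(\C(\sigma),\C(\tau))=0$ unless $\tau\subset\sigma$.

Each complex $K$ therefore gives an exact truncation $X_K\to X$ on
$\C_\infty$. Here $X_K$ is generated by the $\C(\sigma)$ with $\sigma\in K$,
and the cone is generated by the others. For $L\subset K$ let $X_{K,L}$ be
the cone of $X_L\to X_K$. By orthogonality it is functorial for inclusions of
pairs, and there are natural triangles for triples.

For $X\in\C_d$ and $n\geq d$ write $X^{(n)}=c_n\cdots c_{d+1}X$. Define
\[ G_X(K,L)=r\bigl(X^{(n)}_{K,L}\bigr)\in\C
\qquad\text{for }L\subset K\subset2^{[n]}, \]
and write $G_X(K)$ if $L$ is void. This does not depend on $n$. We call the
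vertices in $[d]$ {\em fixed} and all other vertices {\em free}. The functor
$c_m$ takes $\C(\sigma)$ into the subcategory generated by $\C(\sigma)$ and
$\C(\sigma\cup\{m\})$. It follows that
\begin{equation}\label{eq-local}
G_X\text{ depends, on subcomplexes of }K,\text{ only on the truncation }
X_{K\cap2^{[d]}}.
\end{equation}

\begin{lemma}\label{lem-collapse}
An inclusion of pairs which does not change $K\setminus L$ induces an
isomorphism on $G_X$. If $K\setminus L=\{\sigma,\sigma\cup\{i\}\}$ for a free
vertex $i\notin\sigma$, then $G_X(K,L)=0$.
\end{lemma}

\begin{proof}
The first statement holds for the exact functors $X\mapsto X_{K,L}$, since it
holds on each $\C(\tau)$. For the second we may thus assume that $K$ is the
full simplex on $\sigma\cup\{i\}$. Let $n$ be its largest vertex, let
$Y=X^{(n-1)}$, and let $K'$ and $L'$ be the links of $n$ in $K$ and $L$. If
$n=i$, then $K$ and $L$ are the cones on $K'$ and $L'$. So
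$(c_nY)_{K,L}=c_n(Y_{K',L'})$, which is killed by $r$. If $n>i$, then both
simplices of $K\setminus L$ contain $n$. So $Y_{K,L}=0$ and
$(c_nY)_{K,L}=q_n(Y_{K',L'})$. This is killed by $r$ by induction on $n$.
\end{proof}

Thus $G_X$ is a homology theory in the free vertices, although so far it is
defined only on inclusions. Let $\bM_d$ be the stable $\infty$-category of
contravariant functors from $2^{[d]}$ to finite spectra. Extension by zero
embeds $\bM_d$ in $\bM_n$ for $n\geq d$. For $\sigma\subset[d]$ let
$K_\sigma$ be the complex of those sets $s$ of free vertices with
$\sigma\cup s\in K$. Define $\|K\|_d\in\bM_d$ by letting its value at
$\sigma$ be the fiber of $\Sigma^\infty_+|K_\sigma|\to\mS$, or zero if
$K_\sigma$ is void. We say that $X'\in\C_n$ {\em extends} $X\in\C_d$ if an
isomorphism $X'_{2^{[d]}}\iso X$ is given.

\begin{proposition}\label{prop-functor}
For $X\in\C_d$ there is an exact functor $F_X\colon\Ho(\bM_d)\to\C$ with
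isomorphisms $F_X\|K\|_d\iso G_X(K)$, natural for inclusions. If $X'\in\C_n$
extends $X$, then $F_{X'}$ restricts to $F_X$. This is compatible with the
isomorphisms for complexes that have no vertices in $[n]\setminus[d]$.
\end{proposition}

\begin{proof}
Write $G=G_X$.

{\em Step 1: simplicial maps.} Let $K$ be a complex on $[d]\sqcup V$, for any
finite set $V$. A {\em labeling} is a surjection $\pi$ onto $V$ from a finite
set of integers greater than $d$. Let $\pi^*K$ consist of the sets
$\sigma\cup s$ with $\sigma\subset[d]$ and $\sigma\cup\pi(s)\in K$.

Suppose that $\pi'$ extends $\pi$ by one element $i'$, and choose $i$ with
$\pi(i)=\pi'(i')$. The new simplices come in pairs $\{\tau,\tau\cup\{i\}\}$,
which can be added in order of dimension. By Lemma~\ref{lem-collapse},
$G(\pi^*K)\to G(\pi'^*K)$ is an isomorphism. The poset of labelings is
contractible. Indeed, for finitely many labelings $\pi$ there is a labeling
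$\pi_0$ whose domain is disjoint from theirs, and
$\pi\subset\pi\cup\pi_0\supset\pi_0$. So $G(K)=G(\pi^*K)$ is well defined up
to canonical isomorphism.

Let $g\colon K\to K'$ be a simplicial map which fixes $[d]$ and takes $V$ to
$V'$. Choose $\pi$, and extend $g\pi$ to a labeling $\pi'$ of $V'$. Then
$\pi^*K\subset\pi'^*K'$, and this defines $G(g)$. Any two choices of
$(\pi,\pi')$ are connected through their unions with a disjoint third one. So
$G$ is a functor on simplicial maps. The same applies to pairs. The triangles
are natural, excision holds, and $G$ vanishes on cones with a free apex.

{\em Step 2: homotopy invariance.} Let $J$ be a complex on $[d]$, and
consider the functor $N\mapsto G(J*N)$ of nonvoid complexes $N$ of free
vertices, where $*$ is the join. It has long exact sequences and excision,
and it vanishes on cones. By induction on simplices it inverts the last
vertex map $\mathrm{sd}\,N\to N$ and the projection $N\times\Delta^1\to N$.
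By simplicial approximation it inverts all homotopy equivalences.

Call $K\to K'$ a {\em level equivalence} if, for every $\sigma$, either
$K_\sigma$ and $K'_\sigma$ are both void, or both are nonvoid and
$|K_\sigma|\to|K'_\sigma|$ is a homotopy equivalence. Filter $K$ according to
the fixed part $\sigma$ of a simplex. By excision the layers are the objects
$G(2^\sigma*K_\sigma,\partial\sigma*K_\sigma)$. So $G$ inverts level
equivalences.

{\em Step 3: stabilization.} An {\em ad} is a complex $N$ of free vertices
with subcomplexes $N_1,\dots,N_d$. It gives a diagram
$N_\sigma=\bigcap_{i\in\sigma}N_i$ and a complex
$\bar N=\{\sigma\cup s:s\in N_\sigma\}$, which contains $2^{[d]}$. Finite CW
ads are the same as finite CW diagrams on $2^{[d]}$. So $\Ho(\bM_d)$ is the
Spanier-Whitehead category of finite based ads.

Consider the functor $G(\bar N,\bar M)$ of pairs of ads. Simplicial
approximations preserve subcomplexes, so by Step 2 this is a functor on
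homotopy classes of continuous maps of pairs. It has excision and natural
distinguished triangles for triples. As for any homology theory, its reduced
form extends to the Spanier-Whitehead category, with suspension isomorphism
the boundary map of the cone. This defines $F_X$, with
$F_X(\Sigma^\infty|N|/|M|)\iso G(\bar N,\bar M)$. Every distinguished
triangle is isomorphic to a shift of the triangle of a based pair, so $F_X$
is exact.

For a complex $K$, let $N(K)$ be the order complex of those simplices of $K$
which have a free vertex. Let $N(K)_i$ be spanned by those containing $i$.
Taking the last free vertex is a level equivalence
$\overline{N(K)}\to K\cup2^{[d]}$. For a new free vertex $w$ we have
$\Sigma\|K\|_d=\Sigma^\infty|N(w*K)|/|N(K)|$. Hence
\[ \Sigma F_X\|K\|_d\iso G(w*K,K)\iso\Sigma G(K), \]
naturally for inclusions.

Finally, let $X'$ extend $X$. By~\eqref{eq-local}, $G_{X'}$ and
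$G_X=G_{X^{(n)}}$ agree on complexes with no vertices in $[n]\setminus[d]$.
Use labels greater than $n$ in Step 1, and regard an ad as having no vertices
in $N_i$ for $d<i\leq n$. This changes $\bar N$ and $\bar M$ by the same
simplices. By excision, all of the constructions above then agree for $X$ and
$X'$.
\end{proof}

The next lemma says that any map can be realized by attaching a cell to $X$.

\begin{lemma}\label{lem-attach}
Let $X\in\C_d$ and $B\in\bM_d$, and let $\varphi\colon Y\to F_XB$ be a map in
$\C$. Then there are an extension $X'\in\C_n$ of $X$ and a map $a\colon A\to
B$ in the Verdier quotient $\Ho(\bM_n)/\ker F_{X'}$ such that $F_{X'}(a)$ is
isomorphic to $\varphi$ over $F_XB$.
\end{lemma}

\begin{proof}
After a shift, $B$ is the suspension spectrum of a based ad $N$, and so
$B\iso\|\bar N\|_d$. We may thus assume that $B=\|K\|_d$ with
$2^{[d]}\subset K\subsetneq2^{[n]}$. Put $W=X^{(n)}_K$, so that $F_XB=rW$.
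The adjoint of $\varphi$ is a map $\Sigma^{-n}q_n\cdots q_1Y\to W$. Let $X'$
be its cone. The source of this map lies in $\C([n])$, and $[n]\notin K$. So
$X'_K=W$, and $X'$ extends $X$. Moreover $\varphi$ is a fiber of
\[ rW=G_{X'}(K)\longrightarrow G_{X'}(2^{[n]})=rX'. \]
Let $A\to\|K\|_n$ be a fiber of $\|K\|_n\to\|2^{[n]}\|_n$. The exact functor
$F_{X'}$ takes it to a map isomorphic to $\varphi$ over $rW$.

It remains to identify $\|K\|_n$ with $B$ in the quotient. Let
$V=[n]\setminus[d]$, and let $V'$ be a copy of $V$ in the integers greater
than $n$. Let $K'$ and $K''$ be the pullbacks of $K$ along the labelings
$V'\to V$ and $V\sqcup V'\to V$. Since $K''\cap2^{[n]}=K$, the functors
$G_{X'}$ and $G_X$ agree on subcomplexes of $K''$, by~\eqref{eq-local}.
Consider
\[ B=\|K\|_d\to\|K''\|_d\leftarrow\|K'\|_d=\|K'\|_n\to\|K''\|_n
\leftarrow\|K\|_n. \]
The functor $F_{X'}$ takes the first half to the isomorphisms
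$G_X(K)\to G_X(K'')\leftarrow G_X(K')$, and the second half to the same
isomorphisms in reverse. So the zig-zag is an isomorphism in the quotient,
and it induces the identity of $rW$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-deep}]
Proposition~\ref{prop-arrow} provides the categories $\C_n$. Start with
$X=0$ in $\C_0$ and apply Lemma~\ref{lem-attach} repeatedly. The categories
$\C$ and $\Ho(\bM_d)$ are countable up to equivalence. So we can arrange that
every pair $(B,\varphi)$ which appears at some stage is treated at a later
stage. Let $\bM=\bigcup_d\bM_d$. By Proposition~\ref{prop-functor}, the
functors constructed along the way combine to an exact functor
$F\colon\Ho(\bM)\to\C$. The induced functor
\[ \bar F\colon\Ho(\bM)/\ker F\longrightarrow\C \]
reflects isomorphisms. By construction, every map $Y\to\bar FB$ is isomorphic
over $\bar FB$ to the image of a map $A\to B$.

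Taking $B=0$ shows that $\bar F$ is essentially surjective. Given
$\psi\colon\bar FA\to\bar FB$, realize
$(\id,\psi)\colon\bar FA\to\bar F(A\oplus B)$ by a map
$(s,t)\colon A'\to A\oplus B$. Then $s$ is invertible and
$\bar F(ts^{-1})=\psi$. So $\bar F$ is full. A full exact functor which
reflects isomorphisms is faithful, so $\bar F$ is a triangulated equivalence.
Its source is the homotopy category of the stable $\infty$-category
$\bM/\ker F$~\cite[Theorem I.3.3]{NS}.
\end{proof}

\end{document}
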